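\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm: main}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\ko}{\mathcal O}
\newcommand{\kc}{\mathcal C}
\newcommand{\kd}{\mathcal D}
\newcommand{\kn}{\mathcal N}
\newcommand{\kq}{\mathcal Q}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

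\title[Complex structures on spin six-manifolds]{Complex structures on spin six-manifolds,\\ up to blowing up and down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Every closed spin six-manifold becomes a compact complex threefold after finitely many smooth blow-ups and blow-downs, all performed near a wedge of circles. The fundamental group is arbitrary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In real dimension four there are closed almost complex manifolds without any complex structure \cite{VdV66}. Problem 52 of Yau's list \cite{Yau93} predicts that this never happens from dimension six on. The best known test case, Hopf's problem for $S^6$, was settled in \cite{Alp26}; see \cite{Eng26} for a geometric account. Further families on $S^6$ were found by Liu and Rollenske \cite{LR26} and by Viaclovsky \cite{Via26a,Via26b}. There are now also complex structures on $S^2\times S^4$ \cite{GFL26,LLZ26}, on $T^2\times S^4$ \cite{GTY26} and on a rational homology sphere \cite{Wan26}. Each of these papers constructs special threefolds and then identifies their topology.

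For general fundamental groups the closest earlier result is due to Taubes \cite{Tau92}. He showed that every closed oriented four-manifold has an anti-self-dual metric after enough blow-ups, so that every finitely presented group is the fundamental group of a complex twistor space. Kapovich \cite{Kap04} proved a conformally flat analogue for spin four-manifolds. Twistor spaces are sphere bundles over four-manifolds, however, and so they are far from, say, an aspherical six-manifold.

Here we start from a given six-manifold. By a \emph{blow-up} of a smooth six-manifold we mean the following: choose a point or a closed orientable surface, put a complex structure on its normal bundle, and replace it by the projectivised normal bundle. Two manifolds are \emph{birational} if they are connected by finitely many blow-ups and their inverses. This is a smooth notion; the intermediate manifolds need not be complex. We prove that, for spin manifolds, Yau's prediction holds up to this equivalence.

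\begin{mainthm}
Let $M$ be a closed connected spin six-manifold, and let $U\subset M$ be a regular neighbourhood of a wedge of circles generating $\pi_1(M)$. Then finitely many blow-ups and blow-downs inside $U$ turn $M$ into a compact complex threefold $X$.

In particular, there is a map $X\to M$ of degree one which is an isomorphism on fundamental groups and a diffeomorphism over $M\setminus U$.
\end{mainthm}

This applies to all homology six-spheres, to all products of two closed orientable three-manifolds, and to a finite cover of every closed hyperbolic six-manifold. The analogue in dimension four is false: $2(S^1\times S^3)\#(S^2\times S^2)$ is parallelisable, but no compact complex surface has its fundamental group.

\begin{rem}
We do not solve Yau's problem itself. The manifold $M$ is modified, the first Chern class of $X$ is not prescribed, and non-spin manifolds are not treated.
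\end{rem}

The proof has three parts. In Section \ref{sec: top} we make $M$ birational to a Lefschetz fibration over $\IP^1$ which contains a product $V\times\IP^1$, with $V$ a compact four-manifold. The essential outside input is Breen's theorem on folded Lefschetz fibrations \cite{Bre24}. In Section \ref{sec: ruled} we construct an almost complex structure which is integrable off $V\times\IP^1$ and makes the spheres $\{y\}\times\IP^1$ holomorphic with ample normal bundle. For this we let the complex structure of the fibres run through many twistor spheres. This adapts the combs of \cite{GHS03}, which are used with twistor conics for families of tori in \cite{Via26b}; a related Runge theorem is in \cite{Gou12}. In Sections \ref{sec: local} and \ref{sec: analysis} we stretch $V$ until the Nijenhuis tensor is small, and cancel it by smoothing many nodes. The strategy of removing a cokernel by many small bubbles is that of Taubes \cite{Tau92}, see also \cite{DF89}. Our bubbles are conifold transitions in the sense of Clemens and Friedman \cite{Fri86}.

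\subsection{AI use disclosure}
This paper was written by an AI system. The proofs have not been checked by a human or by a proof assistant.

\subsection{Notations}
\begin{itemize}
\item The letter $\zeta$ denotes both a map to $\IP^1$ and a coordinate on $\IP^1$. We write $W_A$ for the part of $W$ over $A\subset\IP^1$.
\item Holomorphic over a closed set means holomorphic over a neighbourhood of it.
\item On a threefold, $T$ is the holomorphic tangent bundle, $\omega$ is the canonical bundle, and $F=\Omega^1\otimes\omega$ is the Serre dual of $T$.
\item We use three $h$-principles in their parametric and relative forms, all found in \cite{EM02}: for equidimensional immersions of manifolds with boundary, for totally real immersions, and for contact structures on open manifolds.
\end{itemize}

\section{Construction of the Lefschetz fibration}\label{sec: top}

\subsection{Flops}
Let $S$ be a two-sphere with trivial normal bundle in an oriented six-manifold $Z$. Blow up a point of $S$, in a complex chart in which $S$ is a line, and do surgery on the proper transform. The framing is unique since $\pi_2(\mathrm{SO}(4))=0$. We call the result the \emph{flop} of $Z$ along $S$.

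\begin{lem}\label{lem: flop}
The flop is birational to $Z$ inside any neighbourhood of $S$. If $Z$ is closed and $x\in H^2(Z,\IZ)$ has degree $n$ on $S$, the flop changes $(x^3,\,p_1x)$ by $(-n^3,-4n)$.
\end{lem}
\begin{proof}
Up to orientation the blow-up is $Z\#\IP^3$, and the proper transform is $S\#\ell$ for a line $\ell$. Surgery on $S\#\ell$ glues the exterior of $S$ to the exterior of $\ell$ along an isomorphism of normal sphere bundles. The exterior of $\ell$ is a tubular neighbourhood of a skew line $\ell'$. Its blow-up along $\ell'$ is a disc bundle over $\ell\times\ell'=\IP(N_\ell)$, whose boundary circles are the Hopf circles in the sphere bundle of $N_\ell$. So the blow-up of the flop along $\ell'$ is a blow-up of $Z$ along $S$.

If $E$ is the exceptional plane over the point, the class that survives the surgery is $x-nE$. The numbers follow, because $E^3=1$ and the blow-up adds $4E^2$ to $p_1$.
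\end{proof}

\subsection{Special fibrations}
\begin{defin}
A \emph{special fibration} is a map $\zeta\colon W\to\IP^1$ from a compact six-manifold with the following structure.
\begin{enumerate}
\item The regular fibre $P$ is connected and is built from handles of index at most two. Near $\partial W=\partial P\times\IP^1$ the map is a product.
\item The critical points, called nodes, lie in distinct fibres and have the local form $\zeta=\mathrm{const}+z_1^2+z_2^2+z_3^2$.
\item Off the nodes, the vertical tangent bundle has an $\SU(2)$-structure. It is independent of $\zeta$ near $\partial W$. Near a node it is given by the complex structure and the residue form.
\end{enumerate}
\end{defin}
By (i), the boundary $\partial P$ is connected and $\pi_1(\partial P)$ surjects onto $\pi_1(P)=\pi_1(W)$. The pair $(W,P)$ has cells of dimension at least two only, and $H_2(W,P)=\IZ$ is detected by the degree of $\zeta$. The same holds for the pair of universal covers. Thus an element of $\pi_2(W)$ of degree zero comes from $\pi_2(P)$.

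\begin{lem}\label{lem: nodes}
\begin{enumerate}
\item Suppose a fibration is special except that some nodes have the form $\bar\zeta=\mathrm{const}+\sum z_i^2$. Then it can be made special by a change near these nodes, without changing $W$.
\item Surgery on an embedded sphere of square $-2$ in a regular fibre turns a special fibration into a special fibration with the same fibre and boundary.
\end{enumerate}
\end{lem}
\begin{proof}
Both parts use Atiyah's simultaneous resolution of $\{\sum z_i^2=\zeta^2,\ |z|\le1\}$ over a small disc. It is a smooth family of surfaces with a nowhere vanishing relative two-form, and its central fibre is a neighbourhood of a $(-2)$-curve.

(i) Over a small circle, $\{\sum z_i^2=\zeta,\ |z|\le 1\}$ is a bundle with fibrewise $\SU(2)$-structure, trivialised near the boundary. Its monodromy $\tau$, with this structure included, satisfies $\tau^2=1$ by the simultaneous resolution. Hence $\tau=\tau^{-1}$, and the two local models can be exchanged. Both are six-balls, and every diffeomorphism of $S^5$ extends over the ball.

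(ii) An $\SU(2)$-structure near the sphere is unique up to homotopy. So we may identify a neighbourhood with the simultaneous resolution. Replace $\zeta^2$ by $\zeta^2-\eps$. This performs surgery on the exceptional curve and creates two nodes.
\end{proof}

We need the following result of Breen \cite[Theorems 1.4--1.6 and 1.8]{Bre24}, which rests on \cite{HH19,GP17,BHH23}. Let $\xi$ be a cooriented contact structure on $M\times\IR$. After a perturbation, $M\times\{0\}$ is a convex hypersurface whose two regions $R_\pm$ are Weinstein; as for any convex hypersurface, $TR_+\cong\xi|_{R_+}$. This is a folded Weinstein structure, and it is supported by a folded Weinstein Lefschetz fibration. That is, up to Weinstein homotopy, $R_+$ and $R_-$ are Lefschetz fibrations over the disc with the same Weinstein fibre $P$. They are glued along an isomorphism of their boundary open books, which is symplectic on the pages.

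\begin{lem}\label{lem: Breen}
There is a framed three-manifold $Y\subset M$ such that $W_0=M\setminus(Y\times D^3)$ is a special fibration, with $\zeta$ equal to the projection on $Y\times S^2$.
\end{lem}
\begin{proof}
Since $M$ is spin, it has an almost complex structure with $c_1=0$. By the $h$-principle we can therefore choose $\xi$ with $c_1(\xi)=0$, and then $c_1(P)=0$. Let $Y$ be the binding. Gluing the two fibrations only along their mapping tori gives $W_0\to\IP^1$. Its vertical bundle has a complex structure which is constant near the boundary.

The first Chern class of the vertical bundle vanishes on $P$, so it is pulled back from $\IP^1$. It also vanishes on a boundary section, so it is zero. A trivialisation of the determinant can be made constant along the boundary, as $H^1(Y\times S^2)=H^1(Y)$. Finally, apply Lemma \ref{lem: nodes}\,(i) to the nodes of $R_-$.
\end{proof}

\subsection{Moving the binding into $U$}
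\begin{prop}\label{prop: fibration}
Inside $U$, the manifold $M$ is birational to a manifold
\[M'=W\cup(V\times\IP^1).\]
Here $W$ is a special fibration, $V$ is a compact four-manifold, and $V\times\IP^1$ lies in the modified $U$. The $\SU(2)$-structure along $\partial W$ extends over $V$.
\end{prop}
\begin{proof}
Put $\pi=\pi_1(M)$.

\step{Step 1: a standard binding.}
Choose a closed connected oriented surface $\Sigma\subset U$ whose fundamental group surjects onto $\pi$. Its normal bundle is trivial. Define $g_1\colon M\to\IR\times\IC$ on a tubular neighbourhood $\Sigma\times\{|w|\le2\}$ by
\[g_1=(|w_1|^2+|w_2|^2-1,\ w_2),\]
and extend it with positive first coordinate. Its zero set $Y_1=\Sigma\times S^1$ bounds $V=\Sigma\times D^2$, which is the preimage of the ray $(-\infty,0]\times\{0\}$. Put
\[M_1=\bigl(M\setminus(Y_1\times D^3)\bigr)\cup(V\times S^2).\]
This replaces $\Sigma\times D^4$ by $\Sigma\times(D^4\#H)$, where $H$ is an $S^2$-bundle over $S^2$. Since $H\#\overline{\IP}{}^2\cong\IP^2\#2\overline{\IP}{}^2$, the manifold $M_1$ is birational to $M$ inside $U$.

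\step{Step 2: a cobordism of bindings.}
Lemma \ref{lem: Breen} gives $g_0\colon M\to\IR^3$ with zero set $Y$ and $g_0/|g_0|=\zeta$ on $W_0$. Let $G\colon M\times I\to\IR^3$ be a generic homotopy from $g_0$ to $g_1$, with zero set $K$.

By changing $G$ we can do surgery on any $S^{k-1}\subset K$, for $k=1,2$, which is null-homotopic in $M\times I$. Indeed, by general position it bounds an embedded disc $D$ which leaves $K$ in the first coordinate direction and does not meet $K$ again. For $k=2$, tube $D$ to meridians of $K$ until $G/|G|$ has degree zero on $D$. The last two differentials of $G$ along $\partial D$ extend to a conormal two-frame on $D$, because the Stiefel manifold $V_2(\IR^{7-k})$ is simply connected. So we may assume that near $D=\{|u|\le1,\ v=w=0\}$ we have
\[G=(1-|u|^2+|v|^2,\ w),\qquad (u,v,w)\in\IR^k\times\IR^{5-k}\times\IR^2.\]
Lowering the first coordinate near $D$ performs the surgery.

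We first make $K$ connected. Since $\pi_1(Y)$ surjects onto $\pi$, each one-handle of $(K,Y)$ closes up to a circle which is null-homotopic in $M\times I$. Surgery on this circle trades the one-handle for a two-handle. We treat the three-handles in the same way, starting from $Y_1$. Now $(K,Y)$ has only two-handles. Thus $P_1=P\cup K$ is built from handles of index at most two, and $\pi_1(P_1)=\pi$.

\step{Step 3: comparing the exteriors.}
The exterior $\mathcal E$ of $K$ in $M\times I$ is a cobordism, relative to the boundary, from the Lefschetz fibration $W_1=W_0\cup(K\times S^2)$ to $M\setminus(Y_1\times D^3)$. All three have fundamental group $\pi$. By excision, the $\IZ[\pi]$-chain complex of $(\mathcal E,W_1)$ is that of $(M\times I,\ M\times\{0\}\cup K\times D^3)$. It is therefore simply equivalent to the complex of $(K,Y)$ shifted by one, which is a based free module in degree three.

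Represent the basis by disjoint embedded three-discs. By the $s$-cobordism theorem, surgery on their boundaries $b_i\in\pi_2(W_1)$ turns $W_1\cup(V\times S^2)$ into $M_1$. The $b_i$ have degree zero, since $G/|G|$ extends $\zeta$ over $\mathcal E$. So they come from $\pi_2(P_1)$.

\step{Step 4: stabilising the fibre.}
The closed manifold $N=P_1\cup V$ bounds the preimage under $G$ of the ray in Step 1. Hence its signature vanishes and its Euler number is even. The $\SU(2)$-structure defines a spin structure on $W_0$. This extends over $M$ and so induces one on $N$. Choose $m,k\ge1$ with $\chi(N)+2m=2k$, and put
\[N_1=m(S^2\times S^2)\,\#\,k\,K3 .\]
Then $2\chi+3\sigma$ vanishes on $N\#N_1$, so its positive spinor bundle has Euler number zero. Hence the $\SU(2)$-structure of $P$ extends over $N\#N_1$. We form the sum in $K$, close to $Y_1$. Then $W_2=W_0\cup((K\#N_1)\times S^2)$ is a special fibration whose boundary structure extends over $V$.

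Choose a basis of $H_2(N_1)$ which contains the factors $e,f$ of one $S^2\times S^2$ and an embedded $(-2)$-sphere $v$ in one $K3$. Add the $b_i$ to this list. Let $b$ be a member other than $e,f,v$. Represent it by an immersed sphere in the fibre, tube it to $f$, and remove the double points by tubing into parallel copies of $e$ (Norman's trick). The result is embedded, has even square, and meets $e$ once. Adding further copies of $\pm e$ makes its square $-2$. Thus some $b+f+ae$ with $a\in\IZ[\pi]$ is an embedded $(-2)$-sphere. So are $e+v$, $f+v$ and $v$.

By Lemma \ref{lem: nodes}\,(ii), surgery on these spheres, placed in distinct fibres, gives a special fibration $W$. Put $M'=W\cup(V\times\IP^1)$.

\step{Step 5: identifying $M'$.}
The new list of spheres differs from the old one by handle slides. By Step 3, $M'$ is therefore the sum of $M_1$ and a manifold $Z$ along spheres $\{\mathrm{pt}\}\times S^2$, where $Z$ is obtained from $N_1\times S^2$ by surgery on a basis of $H_2(N_1)$. The manifold $Z$ is simply connected and spin, with $H^3=0$ and $H^2=\IZ x$, and $(x^3,p_1x)=(0,-48k)$.

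By Wall's classification \cite{Wal66} these data determine $Z$. By Lemma \ref{lem: flop} we obtain the same data from $S^2\times S^4$ by $16k$ flops of degree $1$ and $2k$ flops of degree $-2$. The sum with $S^2\times S^4$ along $S^2$ changes nothing. So $M'$ is obtained from $M_1$ by flops near $V\times S^2$.
\end{proof}

\section{Construction of the almost complex structure}\label{sec: ruled}

\begin{defin}
Let $Z$ be a four-manifold. An almost complex structure $J_{y,\zeta}\oplus i$ on $Z\times\IP^1$ is \emph{ruled} if, for each $y$, the $(0,1)$-spaces of $J_{y,\zeta}$ form a holomorphic subbundle $L_y$ of the trivial bundle $T_yZ\otimes\IC$ on the \emph{ruling} $C_y=\{y\}\times\IP^1$. It is \emph{positively ruled} if, in addition, each quotient $E_y$ satisfies
\[E_y\cong\ko(a)\oplus\ko(b),\qquad 1\le a\le b\le 2a.\]
Freezing $y$ gives an integrable ruled structure on $T_yZ\times\IP^1=\Tot E_y$, the \emph{flat model} at $y$.
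\end{defin}

\begin{prop}\label{prop: J}
After enlarging $V$ by a collar and applying an isotopy, $M'$ has an almost complex structure $J$ with the following properties.
\begin{enumerate}
\item The map $\zeta$ is holomorphic, and $J$ is integrable on a neighbourhood of $W$.
\item $J$ is positively ruled on $V^+\times\IP^1$, where $V^+$ is $V$ with a further collar. This set lies in the modified $U$.
\item Put $W^\circ=M'\setminus(V\times\IP^1)$ and $\kc=(\operatorname{int}V^+\setminus V)\times\IP^1$. The ruling of $\kc$ extends in three ways to connected, positively ruled open sets $O_1,O_2,O_3\subset W^\circ$. Over some disc, $W^\circ$ is covered by open sets $O_k'\subset O_k$ whose pairwise intersections are connected and meet $\kc$.
\end{enumerate}
\end{prop}
Part (iii) is only needed for Lemma \ref{lem: Hartogs}. From now on $P$ is the fibre of $W$ and $Y=\partial P$. We fix a product collar $Y\times[0,4]\times\IP^1$ of $\partial W$ inside the modified $U$. We let $W$ overlap $V\times\IP^1$ slightly, so that the collar can be perturbed.

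\subsection{Local models}
\begin{lem}\label{lem: models}
There is a decomposition $\IP^1=\Delta\cup B$, where $\Delta$ is a finite union of disjoint closed discs, $B$ is a compact domain, and $A=\Delta\cap B$ is a collar of $\partial\Delta$. It comes with
\begin{itemize}
\item a complex structure on $W_\Delta$ for which $\zeta$ and, after an isotopy, the sections of the collar are holomorphic;
\item a fibrewise immersion $f\colon W_B\to\IC^2$ which is holomorphic over $A$.
\end{itemize}
Over one disc $\Delta_0\subset\Delta$ the complex structure is a product. The induced complex structure on the vertical bundle, with the trivialisation $\det df$ over $B$, is homotopic to the given $\SU(2)$-structure.
\end{lem}
\begin{proof}
\step{Step 1: a model at a node.}
Suppose the node lies over $\zeta=0$. Consider the family
\[\mathcal U=\{uv=p(z,\zeta)\},\qquad p=(z^2-\zeta)(z-1),\]
which has one node at the origin. The smooth part of $\mathcal U_0$ is simply connected: it contains $\{u\ne0\}=\IC^*\times\IC$, and the remaining loop is a meridian of the curve $\{u=0,\ z=1\}$.

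The vanishing sphere $S\subset P$ has square $-2$, so it is primitive in the free group $H_2(P)$. Hence $H^k(P,S)=0$ for $k\ge3$ and all constant coefficients. By obstruction theory, a holomorphic identification of the two nodes extends to a map from the smooth part of our singular fibre to the smooth part of $\mathcal U_0$, covered by an isomorphism of $\SU(2)$-bundles. The $h$-principle turns it into an immersion. This extends to a fibrewise immersion $g$ over a small disc, and we pull back the complex structure by $g$.

Choose holomorphic charts adapted to $\zeta$, centred at the collar points of the singular fibre and depending smoothly on the centre. They provide holomorphic sections through these points. Over a smaller disc these sections are close to those of the collar, and we isotope the collar onto them.

\step{Step 2: immersing the smooth fibres of $\mathcal U$.}
The entire function $a\mapsto\int_0^1e^{at^2}dt$ has order one and is not an exponential, so it has a zero $a$. Put
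\[h_0(z,\zeta)=\int_0^ze^{at^2/\zeta}\,dt,\qquad h=\exp\Bigl(2\pi i\,\frac{h_0(z,\zeta)}{h_0(1,\zeta)}\Bigr)-1,\]
over a thin annulus around $0$ on which $h_0(1,\zeta)\ne0$. Then $h$ vanishes at the three roots of $p$, and $\partial_zh$ has no zeros. The map $(u,\,vh/p)$ pulls back the standard two-form of $\IC^2$ to $\partial_zh\cdot du\wedge dz/u$. It is therefore a holomorphic fibrewise immersion.\footnote{Explicit immersions of affine quadrics go back to Loeb; see the discussion in \cite{For03}.} After multiplying one coordinate by a power of $\zeta$, its determinant is homotopic to the residue form. We define $f$ on this annulus by composing with $g$.

\step{Step 3: the remaining obstruction.}
Choose another disc $\Delta_0$. The framings $df$ extend, compatibly with the $\SU(2)$-structure, over the complement of all the discs. Indeed, the relative cells there have dimension at most three. Over $\partial\Delta_0$ the extension differs from a product framing by a map $P\times S^1\to\SU(2)$. This is classified by an element $c\in H^3(P\times S^1)=H^2(P)$.

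Take a loop of totally real immersions $S^2\to\IC^2$ whose complexified differentials differ from a fixed framing, up to homotopy, by a map $S^2\times S^1\to\SU(2)$ of degree one. Make it real analytic and complexify it. We get a holomorphic family, over a thin annulus along $\partial\Delta_0$, of immersions of a neighbourhood $\mathcal V$ of $S^2$ in the affine quadric. Immerse $P$ in $\mathcal V$ compatibly with the $\SU(2)$-structures, so that the generator of $H^2(\mathcal V)$ pulls back to $c$. This defines a product complex structure over $\Delta_0$. It also defines $f$ over the annulus, with the required framing.

Finally, the parametric $h$-principle extends $f$ over $B$.
\end{proof}

\subsection{A Runge theorem with twistor spheres}
Let $j$ be an antilinear automorphism of a complex vector space with $j^2=-1$. For $R\in\IC$ we have
\begin{equation}\label{eq: inverse}
(1+Rj)^{-1}=\frac{1-Rj}{1+|R|^2}.
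\end{equation}
So a pole of $R$ causes no degeneration, provided we twist the target by that pole. This allows us to approximate smooth sections by holomorphic ones.

\begin{lem}\label{lem: Runge}
Let $Z$ be a compact manifold and $\IE\to Z\times B$ a smooth family of holomorphic vector bundles on $B$, with a smooth antilinear $j$ such that $j^2=-1$. Let $\xi$ be a smooth section which is holomorphic over $A$, and let $\eps>0$. Then there are
\begin{itemize}
\item a rational function $R(\zeta)$ with polar divisor $D\subset B\setminus A$ of arbitrarily large degree,
\item a cut-off function $\chi(\zeta)$, equal to $0$ near $A$ and to $1$ near $D$,
\item a smooth family $s$ of holomorphic sections of $\IE(D)$,
\end{itemize}
such that $\Phi=1+\chi Rj\colon\IE\to\IE(D)$ is a real isomorphism, and $\Phi^{-1}s-\xi$ and its first derivatives along $Z$ are smaller than $\eps$.
\end{lem}
\begin{proof}
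All norms include the first derivatives along $Z$. Enlarge $A$ slightly to $A'$, and cut the rest of $B$ by a graph $\Gamma$ into small discs $B_k$. Choose $\zeta_k\in B_k$. There are uniformly bounded holomorphic sections $\sigma_k$ over $B$ which equal $j\xi$ over $\zeta_k$. If the discs are small enough, then $|\sigma_k-j\xi|<\eps$ on $B_k$.

Mergelyan's theorem, applied with parameters, gives a meromorphic section $s_0$ with poles only at the $\zeta_k$ such that $|s_0-\xi|<\eps$ on $A'\cup\Gamma$. This inequality then holds outside suitable closed discs $B_k'\subset B_k$ around $\zeta_k$. By Runge's theorem there is a rational function $h_k$ with a pole at $\zeta_k$, such that $|h_k|>1$ on $B_k'$ and $|h_k|<1$ outside $B_k$. For large $n$ put
\[R=\sum_kh_k^n,\qquad s=s_0+\sum_kh_k^n\sigma_k ,\]
and take $\chi=1$ outside $A'$. On $A'$ all the $h_k^n$ tend to zero. On $B_k$ we have, uniformly as $n\to\infty$,
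\[s-\Phi\xi=(s_0-\xi)+h_k^n(\sigma_k-j\xi)+o(1),\qquad R=h_k^n+o(1).\]
The first term is at most $\eps$ outside $B_k'$. On $B_k'$ it is at most $\eps|h_k|^n$ for large $n$. Thus $|s-\Phi\xi|\le3\eps(1+|R|)$. In particular $s$ is a holomorphic section of $\IE(D)$. Near a pole we have $\Phi=R(R^{-1}+j)$, so $\Phi$ is an isomorphism onto $\IE(D)$. By \eqref{eq: inverse}, $|\Phi^{-1}s-\xi|\le C\eps$ with $C$ depending only on $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: J}}\

\step{Step 1: three collars.}
Choose three copies $\Gamma_1,\Gamma_2,\Gamma_3$ of a two-dimensional spine of $P$ in general position. They have no common point. Triangulate $P$ with the $\Gamma_k$ as subcomplexes, and let $P_k$ be the complement of a small derived neighbourhood of $\Gamma_k$. The $P_k$ cover $P$. Their pairwise intersections are connected, being complements of regular neighbourhoods of two-complexes.

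Each $\overline{P}_k$ lies in a collar of $Y$. Hence there are fibrewise embeddings
\[c_k\colon Y\times[0,4]\times\IP^1\to W\]
which agree with the given collar on $Y\times[0,3]$, have holomorphic sections over $\Delta$, and contain a neighbourhood of $\overline{P}_k\times\Delta_0$ in their image.

\step{Step 2: linear data over $V$.}
Let $c_y$ be one of the sections in these collars, and let $\IE_y$ be the vertical tangent bundle along it. It is holomorphic over $\Delta$ and trivialised by $df$ over $B$. So it is a holomorphic bundle on $\IP^1$, with a clutching function $G_y$ on $A$. Over $B$ it carries the standard $j$ of $\IC^2$. Differentiating in $y$ gives a real linear map $\xi_y$ from the tangent space at $y$ to the smooth sections of $\IE_y$. It is an isomorphism onto each fibre, and it is holomorphic over $\Delta$.

The data $(\IE,\xi,j)$ extend over $V$. Indeed, consider the complex structures induced by $\xi$ and the trivialisations of their determinants over $B$. They extend by Lemma \ref{lem: models} and Proposition \ref{prop: fibration}. We can take the extension holomorphic over $\Delta$, because both the holomorphic and the continuous maps from a disc to a complex manifold retract onto the constant maps. We extend the $\db$-operator and the Hermitian metric by a partition of unity. The metric and the determinant define $j$.

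Next we replace $f$ and $\xi$ over $B$ by $(p+qj)f$ and $(p+qj)\xi$. Here $(p,q)\colon B\to\IC^2\setminus\{0\}$ equals $(1,0)$ near $A$, except that $p$ is a power of the disc coordinate along $\partial\Delta_0$. This twists every $\IE_y$ by an arbitrary $\ko(n)$. So we may assume that $H^1(\IP^1,\IE_y)=0$ for all $y$. Then
\begin{equation}\label{eq: Cousin}
(u,w)\longmapsto G_yu-w
\end{equation}
maps pairs of holomorphic sections over $\Delta$ and $B$ onto the holomorphic sections over $A$. It has a right inverse, bounded in the supremum norm and smooth in $y$.

\step{Step 3: the integrable part.}
Apply Lemma \ref{lem: Runge} simultaneously to the three maps $f\circ c_k$ and to $\xi$ on $V\cup(Y\times[0,1])$. Here $\xi$ is viewed as a section of the bundle of real linear maps to $\IE$. The map
\[(\zeta,\Phi f)\colon W_B\to\Tot\bigl(\ko(D)^2\bigr)\]
is a local diffeomorphism, and we pull back the complex structure. Since $\Phi=1$ over $A$, this agrees there with the structure on $W_\Delta$. So $W$ is now a complex manifold.

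Choose fibrewise holomorphic charts around $c_y|_\Delta$, modelled on $\IE_y|_\Delta$ and smooth in $y$. In these charts $f$ becomes a holomorphic map $f_y(\zeta,u)$ over $A$, with derivative $G_y$ at $u=0$. Let $s_y$ be the approximation of $f\circ c_y$. By \eqref{eq: Cousin} and the implicit function theorem, the equation
\[f_y(\zeta,u(\zeta))=s_y(\zeta)+w(\zeta)\qquad(\zeta\in A)\]
has a solution $(u,w)$ which is $O(\eps)$ together with its $y$-derivatives. The constants do not depend on $D$.

Now $\Phi^{-1}(s_y+w)$ is close to $f\circ c_y$, so it lifts through $f$. Together with $u$ it gives a holomorphic section of $W$. For small $\eps$ these sections form fibrewise embeddings close to the $c_k$. We make the same choices for all $k$ on $Y\times[0,3]$, which is possible because the approximations and the right inverses can be patched by cut-off functions of $y$. We use the perturbed collar to attach $V\times\IP^1$.

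\step{Step 4: extension over $V$.}
A ruled structure is given by a triple $(G',\xi_\Delta,\xi_B)$ with $\xi_B=G'\xi_\Delta$ on $A$. Here $G'$ is a clutching function, and $\xi_\Delta$ and $\xi_B$ send tangent vectors to holomorphic sections of $\IE|_\Delta$ and $\IE(D)|_B$, isomorphically onto each fibre.

On $Y\times[0,1]$, differentiating the sections of Step 3 gives such a triple, with
\[(G',\ \xi_\Delta,\ \Phi^{-1}\xi_B)=(G,\xi,\xi)+O(\eps).\]
On $V\cup(Y\times[0,1])$, Lemma \ref{lem: Runge} gives a triple $(G,\xi,s)$ with the same estimate, which matches on $A$ up to $O(\eps)$. Interpolate between the two triples across $Y\times[0,1]$. Then remove the mismatch by a right inverse of \eqref{eq: Cousin} for the interpolated clutching function. This correction vanishes wherever there was no mismatch. We obtain a ruled structure on $V\times\IP^1$ and the collar, which agrees with the complex structure of $W$ beyond $Y\times\{1\}$.

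Each $E_y$ is the twist by $D$ of a bundle of fixed degree with $H^1=0$. Only finitely many splitting types have this property, so all our rulings are positive if $\deg D$ is large. Finally, put $V^+=V\cup(Y\times[0,3])$, replace $V$ by $V\cup(Y\times[0,2])$, let $O_k$ be the rest of the $k$-th collar, and let $O_k'=(P_k\times\operatorname{int}\Delta_0)\cap W^\circ$.\qed

\section{Local preparations}\label{sec: local}
The obstructions to correcting $J$ lie in $H^2(T)$. We study the dual group $H^1(F)$.

\subsection{Cohomology near the rulings}
Let $Z\times\IP^1$ be integrable and positively ruled, with $Z$ connected. The bundle
\[F|_{C_y}=\bigl(E_y^*\oplus\ko(-2)\bigr)\otimes\ko(-2-a-b)\]
is negative, so $H^0(Z\times\IP^1,F)=0$. A class in $H^1(Z\times\IP^1,F)$ restricts to elements $\varphi(y)\in H^1(C_y,F)$. We call $\varphi$ its \emph{transform}; it is a version of the Penrose transform.

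\begin{lem}\label{lem: Penrose}
\begin{enumerate}
\item The transform identifies $H^1(Z\times\IP^1,F)$ with the kernel of a first order operator $\kd$ on $Z$ with injective symbol.
\item A solution of $\kd\varphi=0$ which vanishes on an open set is zero.
\item On a flat model, every tempered solution is a polynomial.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The splitting $T^{0,1}=L\oplus\IC\partial_{\bar\zeta}$ makes the Dolbeault complex a double complex. The bundle $L_y^*$ is globally generated of degree $a+b$, so each $F\otimes\Lambda^qL^*$ is negative on $C_y$. Thus only first cohomology survives along the rulings, and $\kd$ is the induced operator from $H^1(C_y,F)$ to $H^1(C_y,F\otimes L^*)$. A non-zero real covector gives a nowhere vanishing section of $L_y^*$, and hence an exact sequence
\[0\to F\to F\otimes L^*\to F\otimes\Lambda^2L^*\to0.\]
The symbol is the induced map on $H^1$. It is injective because the last term has no sections.

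(ii) The rulings lie in one component of the complex manifold of sections $C$ with ample normal bundle. On it the groups $H^1(C,F)$ form a holomorphic bundle, and the class defines a holomorphic section. By (i), this section vanishes on an open set.

(iii) The bundle $F$ is a translation invariant extension of two bundles pulled back from $\IP^1$. So $\kd$ has constant coefficients and is block triangular, with homogeneous diagonal blocks of injective symbol. The Fourier transform of $\varphi$ is therefore supported at the origin.
\end{proof}

\begin{lem}\label{lem: Hartogs}
The restriction $H^1(W^\circ,F)\to H^1(\kc,F)$ is injective.
\end{lem}
\begin{proof}
Let $\alpha$ be a closed form on $W^\circ$ with $\alpha=\db\beta$ on $\kc$. Call a point of $\IP^1$ good if $\beta$ extends as a primitive of $\alpha$ over the preimage of a disc around it. Such extensions are unique by the identity theorem. By Lemma \ref{lem: Penrose}, $\beta$ extends to each $O_k$, and these extensions agree on the connected sets $O_k'\cap O_l'$. So good points exist.

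Suppose that $\zeta_0$ lies on the boundary of a disc of good points, or is the centre of a punctured disc of good points. Near a smooth point of the fibre over $\zeta_0$, subtract a local primitive from $\beta$. We obtain a holomorphic section over the good side. By Hartogs' lemma, if it extends across one point of $\{\zeta=\zeta_0\}$ in a coordinate polydisc, then it extends across all of them. It does extend at the points of $\kc$, and the smooth part of the fibre is connected. A node is an isolated point and hence removable. Thus $\zeta_0$ is good. It follows that all points are good.
\end{proof}

\subsection{Nodes and bubbles}
Put $Q_t=\{z\in\IC^4:\sum z_i^2=t\}$, and let $\tilde Q=\Tot(\ko(-1)^2)$ be a small resolution of $Q_0$. The map
\begin{equation}\label{eq: smoothing}
z\longmapsto z+\frac{t\bar z}{2|z|^2}
\end{equation}
sends $Q_0\setminus\{0\}$ to $Q_t$. For small $t$ it pulls back the complex structure on $\{|z|\ge1\}$ to a Beltrami form $\mu_t=t\mu_1+O(|t|^2)$. Up to sign, $\mu_1=\db\vartheta$ with $\vartheta=\sum\bar z_i\partial_{z_i}/2|z|^2$. Fix a cut-off function $\chi$ equal to $1$ for $|z|\le2$ and to $0$ for $|z|\ge3$, and put
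\[\nu=\db(\chi\mu_1)\in\Omega^{0,2}(T).\]

\begin{lem}\label{lem: node}
A closed $F$-valued $(0,1)$-form $\alpha$ on $Q_0\cap\{0<|z|<4\}$ with $\int\nu\wedge\alpha=0$ is exact.
\end{lem}
\begin{proof}
Trivialise $\omega$ by the residue form $\Omega$, and use the conormal sequence $0\to\ko\to\ko^4\to\Omega^1\to0$. The node is Gorenstein of dimension three. So on the punctured neighbourhood $H^1(\ko)=0$, and $H^2(\ko)$ is dual to the local ring by integration against $\Omega$ over the link. The connecting map thus embeds $H^1(F)$ into the line in $H^2(\ko)$ annihilated by all $z_i$, and integration over the link is injective on this line. The vector field $\vartheta$ splits the sequence smoothly, so the image of $\alpha$ is the contraction $\pm\mu_1\wedge\alpha$. By Stokes' theorem its integral over the link is $\pm\int\nu\wedge\alpha$.
\end{proof}

\begin{defin}
A \emph{bubble} in a complex threefold over $\IP^1$ consists of a holomorphic section $C$ and the following data. We blow up finitely many points $p_i\in C$. In some, but not all, of the exceptional planes we then blow up a line meeting the proper transform of $C$. Finally, a neighbourhood of the last proper transform $C'$ is identified with $\tilde Q\cap\{|z|<4\}$.
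\end{defin}
Put $m_i=3$ if a line over $p_i$ is blown up, and $m_i=2$ otherwise. The canonical bundle is trivial on $C'$, so $\omega^{-1}|_C$ has a section $\kappa$ with divisor $\sum m_ip_i$. The bubble defines a linear form on $H^1(F)$,
\[I(\alpha)=\int_C\kappa\,\alpha .\]
This is the integral over $C'$ of the pull-back of $\alpha$.

Suppose $C$ has normal bundle $\ko(a)\oplus\ko(b)$ with $1\le a\le b\le2a$. Then any $a+1$ points of $C$ carry a bubble. We blow up, over $b-a$ of them, the line in the direction of $\ko(a)$. This gives $C'$ the normal bundle $\ko(-1)^2$, and such a curve has a standard neighbourhood.

\begin{lem}\label{lem: descent}
Let $\tilde X\to X$ be the blow-up belonging to a locally finite family of disjoint bubbles, and put $X^*=\tilde X\setminus\bigcup C_j'$. Let $\alpha$ be a closed $F$-valued $(0,1)$-form on $X^*$ with $\int\nu_j\wedge\alpha=0$ for all $j$. Then its class is the pull-back of a class $\alpha_0\in H^1(X,F)$ with $I_j(\alpha_0)=0$ for all $j$.
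\end{lem}
\begin{proof}
By Lemma \ref{lem: node} we may assume that $\alpha$ vanishes near the $C_j'$, so that it is a form on $\tilde X$. By Scheja's extension theorem, its class off the exceptional divisors extends across the blown-up points to a class $\alpha_0$ on $X$.

The difference between $\alpha$ and the pull-back of $\alpha_0$ then comes from the groups $H^1_c(\tilde{\mathbb B},F)$, where $\tilde{\mathbb B}$ is the preimage of a small ball around one of the points. These groups are dual to $H^2(\tilde{\mathbb B},T)$. For a blow-up with smooth centre, $T$ has no higher direct images, and its direct image consists of the vector fields tangent to the centre. Our lines have normal bundle $\ko(1)\oplus\ko(-1)$, which has no $H^1$. Hence $H^2(\tilde{\mathbb B},T)=0$. So the pull-back of $\alpha_0$ is cohomologous to $\alpha$, and in particular it is exact near each $C_j'$.
\end{proof}

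\begin{lem}\label{lem: detect}
Let $\Tot E$ be a positively ruled flat model, and let $\mathcal P\subset H^1(\Tot E,F)$ be finite-dimensional. Then every neighbourhood of the zero section contains finitely many disjoint bubbles which \emph{detect} $\mathcal P$, meaning that the $I_j$ have no common zero on $\mathcal P\setminus\{0\}$.
\end{lem}
\begin{proof}
The canonical bundle is pulled back from $\ko(-n)$, where $n=a+b+2$. Trivialise it over $\IC$, so that each $\kappa$ is a polynomial in $\zeta$ of degree at most $n$. A class is represented by a \v Cech cocycle $\eta$, which is a holomorphic one-form over $\IC^*$. Up to a constant, its value on a bubble along the section $s$ is
\[I(s,\kappa)=\oint\kappa\,s^*\eta .\]

Suppose that this vanishes for all $s$ and all polynomials $\kappa$. Differentiating in the direction $v\in H^0(E)$ gives
\[\oint s^*\bigl(\kappa\,\iota_vd\eta-\eta(v)\,d\kappa\bigr)=0.\]
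Take $v\in H^0(E(-1))$ and $\deg\kappa\le n-1$. Apply the identity to $(\zeta v,\kappa)$ and to $(v,\zeta\kappa)$, and subtract. We get $\oint\eta(v)\,\kappa\,d\zeta=0$. The products $\kappa v$ span $H^0(E(n-2))$. By Serre duality on the rulings, both components of the transform vanish. So the class is zero by Lemma \ref{lem: Penrose}.

The polynomials $\kappa$ coming from bubbles span all polynomials of degree at most $n$, since every $(\zeta-c)^n$ is a limit of them. Moreover $I$ is holomorphic in $s$. Hence a non-zero class is detected by a bubble along a general small section, and such a section misses any finitely many given ones. Now use induction on $\dim\mathcal P$.
\end{proof}

\section{Solving the integrability equation}\label{sec: analysis}

\subsection{Approximate solutions}
Fix a metric $g$ on $V^+$, and a function $x$ which is a collar coordinate near $\partial V$ and on $V^+\setminus V$, with $V=\{x\le0\}$. Let $\rho\ge1$ be smooth, with $\rho(s)=1$ for $s\le\frac12$ and $\rho(s)=s^2$ for $s\ge2$. For large $\lambda$ put
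\[r=\lambda^{-1}\rho(\sqrt\lambda\,x),\qquad g_\lambda=r^{-2}g .\]
Thus $r=\lambda^{-1}$ on $V$, and $r\to x^2$ outside $V$ as $\lambda\to\infty$. The function $r^{-1/2}$ is uniformly Lipschitz for $g_\lambda$. So on a ball of radius $R\ge1$, the function $r$ varies by a factor of at most $CR^2$, and the ball has volume at most $CR^{20}$.

Fix a Hermitian metric on $M'$ for which the factors of $V^+\times\IP^1$ are orthogonal. Multiply its $V^+$-part by $r^{-2}$, and extend the result over $M'$ independently of $\lambda$. A \emph{tube} is the product of a $g_\lambda$-ball with $\IP^1$. On a tube of fixed radius around $y$, in rescaled coordinates, $J$ differs from the flat model by $O(r(y))$ in every $C^k$-norm.

Let $\mathcal P_y\subset H^1(\Tot E_y,F)$ consist of the classes whose transform is a polynomial of degree at most $10$. By Lemma \ref{lem: detect}, some system of bubbles in the unit tube detects $\mathcal P_y$. The space $\mathcal P_y$ is the kernel of a matrix depending continuously on $y$. So all nearby systems detect $\mathcal P_{y'}$ for $y'$ near $y$.

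Nearby systems exist in every integrable ruled structure close to the flat model. This follows from Hamilton's theorem \cite{Ham77}: on a relatively compact strictly pseudoconvex domain with $H^1(T)=0$, every sufficiently close complex structure is induced by an embedding close to the inclusion. We apply it first to balls around the points $p_i$, and then to a neighbourhood of $C'$ in $\tilde Q$. By compactness, finitely many reference systems serve for all $y$.

Fix a small $x_0>0$, and choose a maximal $10$-separated net in $(\{x\le x_0\},g_\lambda)$. If $J$ is not integrable on the tube of radius $3$ at a net point, then $r=\lambda^{-1}$ there. In that case we change $J$ on this tube by $O(\lambda^{-1})$, so that it is flat on the tube of radius $2$. Now we place a system of bubbles at each net point, close to a suitable reference system. All these data range over precompact families. Let $\tilde M_\lambda$ be the resulting blow-up, with curves $C_j'$.

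For $t=(t_j)$ with $|t_j|\le\lambda^{-1/2}$ we define an almost complex manifold $X_{\lambda,t}$. If $t_j\ne0$, replace the set $\{|z|\le1\}$ around $C_j'$ by the corresponding part of $Q_{t_j}$, attached by \eqref{eq: smoothing}. On $\{1\le|z|\le3\}$ use the Beltrami form $\chi\mu_{t_j}$. If $t_j=0$, simply delete $C_j'$. In both cases we call the inner piece a \emph{neck}.

On the necks we use the Euclidean metric divided by $|z|^2$. We join it to the previous metric inside the tubes of radius $2$, uniformly and continuously in $t$. The manifolds $X_{\lambda,t}$ are then complete, with uniformly bounded geometry and uniformly polynomial volume growth. Their Nijenhuis tensor, suitably normalised, is
\begin{equation}\label{eq: Nijenhuis}
\kn=\sum_jt_j\nu_j+e,\qquad e=O(\lambda^{-1})\ \text{ in every }C^k,
\end{equation}
and $e$ vanishes on the necks. Here $\nu_j$ is projected to the new type $(0,2)$.

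Finally, on the necks we multiply the metric of the coefficient bundle $T$ by the weight $|z|^{-2m}$, for a large fixed $m$. All norms and adjoints below use this weight. The operator $\db$ on $T$-valued forms is the canonical one of the almost complex structure.

\subsection{The uniform estimate}
For $\psi\in\Omega^{0,q}(T)$ put
\[\kq(\psi)=\|\db\psi\|^2+\|\db^*\psi\|^2+\sum_j|\langle\psi,\nu_j\rangle|^2 ,\]
where the norms are $L^2$-norms and the sum is omitted for $q=3$.

\begin{prop}\label{prop: gap}
There is $c>0$ such that $\kq(\psi)\ge c\|\psi\|^2$ for $q=2,3$, all large $\lambda$, all $t$, and all compactly supported $\psi$.
\end{prop}
\begin{proof}
We run the argument first for $q=3$ and then for $q=2$. Divide $X_{\lambda,t}$ into \emph{cells}: the parts over the Voronoi cells of the net in $\{x\le2x_0\}$, and the remainder.

\step{Step 1: the necks.}
On a neck, $i\partial\db\log|z|^2$ is semipositive and has two eigenvalues equal to $1$. So the sum of its $q$ smallest eigenvalues is at least $1$. All other curvature and torsion terms are bounded independently of $m$. For $\psi$ supported in a neck, the Bochner--Kodaira--Nakano inequality for Hermitian metrics \cite[Chapter VII]{Dem} thus gives
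\[\kq(\psi)\ge(C^{-1}m-C)\|\psi\|^2\ge\|\psi\|^2\]
if $m$ is large. Now let $\psi$ be arbitrary, and apply this after multiplying by a slowly varying cut-off function. We find that the square norm of $\psi$ on $\{|z|\le e^{-R}\}$ is at most $C(\kq+R^{-2}\|\psi\|^2)$, with both terms computed on the cell. So no mass escapes into the necks in the limits below.

\step{Step 2: limits.}
We will take pointed limits as $\lambda\to\infty$. Then all $t_j$ tend to zero, so a limit is a manifold $X^*$ as in Lemma \ref{lem: descent}. It comes from a flat model if $r\to0$ at the base points, and from $W^\circ$ if the base point is fixed in $W^\circ$.

Suppose that forms $\psi_n$ are locally bounded in $L^2$ and that their local contributions to $\kq$ tend to zero. By G\aa rding's inequality, a subsequence converges locally in $L^2$. The Hodge star turns the limit into an $F$-valued $(0,3-q)$-form $\alpha$ with $\db\alpha=\db^*\alpha=0$. The metric on $F$ has the weight $|z|^{2m}$. If $q=3$, then $\alpha$ is a holomorphic section. It vanishes on the rulings, so it is zero. If $q=2$, we also have $\int\nu_j\wedge\alpha=0$ for all $j$, and Lemma \ref{lem: descent} gives a class $\alpha_0$.

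We claim: \emph{if $\alpha_0=0$ and the norms of $\alpha$ on the cells grow at most polynomially, then $\alpha=0$.} Write $\alpha=\db\beta$. Outside the tubes of radius $2$, the norm of $\beta$ on each ruling is bounded by that of $\alpha$, because $F$ is negative on it.

Next, $\beta$ is square integrable on each neck. Indeed, each $z\in Q_0\setminus\{0\}$ lies in a linear plane contained in $Q_0$. So it is the centre of an affine disc orthogonal to $z$, with boundary at radius $2|z|$. The Cauchy--Pompeiu formula on these discs gives, for the unweighted norms,
\[\sup_{|z|=s}|\beta|\le C_0\Bigl(\sup_{|z|=2s}|\beta|+\sup_{s\le|z|\le2s}|\alpha|\Bigr).\]
Here $C_0$ is independent of $s$ and $m$, and we take $2^m>2C_0$. The weighted suprema of the harmonic form $\alpha$ on dyadic shells are square summable. Hence so are those of $\beta$.

The case $q=3$ of the proposition passes to the limit. It says that $c\|\beta'\|^2\le\|\db\beta'\|^2$ for square integrable sections $\beta'$ of $F$. Apply this to $\beta$, cut off between the radii $2$ and $3$ of a tube. This bounds $\beta$ inside the tubes as well, so $\beta$ grows at most polynomially. Since $\db^*\db\beta=0$, the function $u=e^{-\delta\operatorname{dist}}$ satisfies
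\[c\|u\beta\|^2\le\|\db(u\beta)\|^2=\|\beta\,\db u\|^2\le\delta^2\|u\beta\|^2.\]
For small $\delta$ we get $\beta=0$, which proves the claim.

\step{Step 3: the estimate near $V$.}
We show that the estimate holds for forms supported over $\{x\le x_1\}$, for some $x_1>0$. If not, there are forms $\psi_n$ with $\kq(\psi_n)\le\eps_n\|\psi_n\|^2$, where $\eps_n\to0$, $\lambda_n\to\infty$, and $r\to0$ on the supports.

Let $a_k$ and $e_k$ be the contributions of the $k$-th cell to $\|\psi_n\|^2$ and to $\kq(\psi_n)$. Let $d_{ik}$ be the distance between net points. The sums $\sum_i(1+d_{ik})^{-22}$ are bounded. Averaging over $i$, we find a cell with $a_i>0$ and
\[\sum_k(1+d_{ik})^{-22}\,(a_k+e_k/\eps_n)\le Ca_i .\]
Normalise $a_i=1$ and take the limit based at this cell. By Step 1 we obtain $\alpha\ne0$ over a flat model $\Tot E_y$. For $q=3$ this is already a contradiction.

For $q=2$, let $\varphi$ be the transform of $\alpha_0$. Outside the tubes it is bounded by $\alpha$. Inside, it is bounded by its values between the radii $2$ and $3$, since $\|\varphi'\|\le C\|\kd\varphi'\|$ for $\varphi'$ supported in a fixed ball. Thus
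\[\int_{\IR^4}|\varphi(v)|^2(1+|v|)^{-22}\,dv<\infty .\]
By Lemma \ref{lem: Penrose}\,(iii), $\alpha_0$ lies in $\mathcal P_y$. The bubbles in the base cell detect $\mathcal P_y$, and all $I_j(\alpha_0)$ vanish. So $\alpha_0=0$, and Step 2 gives $\alpha=0$, a contradiction.

\step{Step 4: the global estimate.}
Suppose that $\|\psi_n\|=1$, $\kq(\psi_n)\to0$ and $\lambda_n\to\infty$. The region $\{0<x<x_1\}$ is infinitely long for the metric $x^{-4}g$. So we can cut off across it with arbitrarily small gradient, by a function which is constant on each tube of radius $2$. By Step 3, a definite part of the mass then lies in a fixed bounded set of cells. We obtain a non-zero square integrable limit $\alpha$ over $W^\circ$. Again this finishes the case $q=3$.

Let $q=2$. The estimate of Step 3 passes to the limit. Apply it after multiplying by bounded truncations of $e^{\delta/x}$, cut off at $x_1$ and made constant on the tubes. Since $1/x$ is Lipschitz for $x^{-4}g$, this gives $e^{\delta/x}\alpha\in L^2$ for small $\delta$.

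Let $\varphi$ be the transform of $\alpha_0|_\kc$. As in Step 3, it has the same decay. The rescaled norms differ from the fixed ones by powers of $x$, so $\varphi/x$ is square integrable for the fixed metric. The structure $J$ is integrable and positively ruled on both sides of $\{x=0\}$. Hence the extension of $\varphi$ by zero is a weak solution of $\kd\varphi=0$ there, and it is smooth by ellipticity. By Lemma \ref{lem: Penrose} we get $\alpha_0|_\kc=0$, and by Lemma \ref{lem: Hartogs} we get $\alpha_0=0$. Step 2 gives $\alpha=0$, a contradiction.
\end{proof}

\subsection{The non-linear problem}
\begin{prop}\label{prop: integrable}
For large $\lambda$, surgery on some of the spheres $C_j'\subset\tilde M_\lambda$ gives a manifold with a complex structure.
\end{prop}
\begin{proof}
Consider the operator
\[\square=\db\db^*+\db^*\db+\sum_j\langle\,\cdot\,,\nu_j\rangle\nu_j\]
on $(0,2)$-forms, and the same operator without the sum on $(0,3)$-forms. By Proposition \ref{prop: gap} it is uniformly invertible on $L^2$. This persists after conjugation by $e^{\delta\operatorname{dist}}$ for small $\delta$, so the inverse decays exponentially off the diagonal. The volume growth is polynomial. Schauder estimates therefore show that $\square\colon C^{k+2,1/2}\to C^{k,1/2}$ is an isomorphism, with inverse bounded independently of $\lambda$ and $t$.

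A small $\mu\in\Omega^{0,1}(T)$ defines an almost complex structure with Nijenhuis tensor
\[\kn(\mu)=\kn+\db\mu+\mathcal R(\mu),\]
where $\mathcal R$ is at least quadratic in $(\mu,\nabla\mu)$. Our weighted norms dominate the unweighted ones, so $\mathcal R$ satisfies the usual uniform quadratic estimates. By \eqref{eq: Nijenhuis} and the contraction principle, the equation
\[\square\psi=-e-\mathcal R(\db^*\psi)\]
has a unique small solution $\psi_t$, and $\psi_t=O(\lambda^{-1})$ in $C^{3,1/2}$. With $\mu=\db^*\psi_t$ and $\gamma=\db\psi_t$, the equation reads
\begin{equation}\label{eq: solved}
\kn(\mu)=\sum_j\bigl(t_j-\langle\psi_t,\nu_j\rangle\bigr)\nu_j-\db^*\gamma .
\end{equation}

Fix a large $\lambda$. The map $t\mapsto(\langle\psi_t,\nu_j\rangle)_j$ is continuous, also where some $t_j$ vanish. Indeed, if $t_n\to t$, then a subsequence of the $\psi_{t_n}$ converges on compact subsets of $X_{\lambda,t}$ to a small solution, which must be $\psi_t$. The map sends the polydisc of radius $\lambda^{-1/2}$ into the polydisc of radius $C\lambda^{-1}$. By Brouwer's theorem it has a fixed point $t$.

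For this $t$, equation \eqref{eq: solved} becomes $\kn(\mu)=-\db^*\gamma$. By the Jacobi identity, $\kn(\mu)$ is closed for the $\db$-operator of the structure $\mu$. This operator differs from ours by a first order operator with coefficients of size $O(\lambda^{-1})$. Hence
\[\|\gamma\|_{C^{2,1/2}}\le C\|\db\db^*\gamma\|_{C^{0,1/2}}\le C\lambda^{-1}\|\gamma\|_{C^{2,1/2}} .\]
So $\gamma=0$, and $\mu$ is integrable.

Where $t_j\ne0$, we have performed surgery on $C_j'$. Where $t_j=0$, the form $\mu$ and its first two derivatives are $O(|z|^m)$ in the neck metric. For large $m$ it therefore extends by zero across $C_j'$ as a form of class $C^2$. We obtain an integrable structure of class $C^2$ on a closed manifold. It is a complex structure by \cite{NW63}.
\end{proof}

\section{Conclusions}
We can now assemble the proof of the theorem announced in the introduction.

\begin{thm}\label{thm: main}
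Let $M$ be a closed connected spin six-manifold, and let $U\subset M$ be a regular neighbourhood of a wedge of circles generating $\pi_1(M)$. Then finitely many blow-ups and blow-downs inside $U$ turn $M$ into a compact complex threefold $X$.

In particular, there is a map $X\to M$ of degree one which is an isomorphism on fundamental groups and a diffeomorphism over $M\setminus U$.
\end{thm}
\begin{proof}
By Proposition \ref{prop: fibration}, $M$ is birational to $M'$ inside $U$. Propositions \ref{prop: J} and \ref{prop: integrable} give a complex threefold $X$, obtained from a blow-up of $M'$ by surgery on some of the curves $C_j'$. All of this takes place in $V^+\times\IP^1$. Each bubble has a point over which no line is blown up, and we may blow up this point last. That blow-up and the surgery together form a flop. By Lemma \ref{lem: flop}, $X$ is birational to $M$ inside $U$.

Write $X=(M\setminus U)\cup U'$. Blow-ups preserve the fundamental group, so $\pi_1(U')\cong\pi_1(\partial U)\cong\pi_1(U)$. Since $U$ is aspherical, the identity of $\partial U$ extends to a map $U'\to U$. The resulting map $X\to M$ is an isomorphism on fundamental groups by the Seifert--van Kampen theorem. Its degree is $\pm1$, and we can fix the sign by conjugating the complex structure.
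\end{proof}

\begin{cor}
\begin{enumerate}
\item Let $\pi$ be a finitely presented group. Every class in the image of $\Omega_6^{\mathrm{Spin}}(B\pi)\to H_6(\pi,\IZ)$ is the image of the fundamental class of a compact complex threefold with fundamental group $\pi$.
\item Every closed real hyperbolic six-manifold has a finite cover which is birational to a compact complex threefold.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), use surgery to represent the class by a connected spin manifold with fundamental group $\pi$. For (ii), some finite cover is stably parallelisable \cite{Sul79}, and hence spin.
\end{proof}

\begin{rem}
The threefolds in (ii) do not even have the fundamental group of a K\"ahler manifold \cite{CT89}. More generally, if some closed spin six-manifold carries no complex structure, then no invariant of smooth blow-ups and blow-downs can prove it.
\end{rem}

\end{document}
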